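\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathrm D}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\ph}{\varphi}
\newcommand{\eps}{\varepsilon}
\begin{document}

\title{\textbf{SOS crystal: when does it have a flat facet?}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Solid-On-Solid surface over an $N\times N$ box, conditioned to enclose a volume of order $N^3$. Bodineau, Schonmann and Shlosman showed that at very low temperature this crystal has a flat facet, up to a possible extra monolayer. They conjectured that the facet exists exactly below the roughening temperature. We prove this conjecture. We also show that, at every temperature below roughening, the monolayer is absent and the microscopic facet fills the whole flat top of the limit shape.
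\end{abstract}

\section{Introduction}

An equilibrium crystal can be called faceted in three senses. Its limit shape may have a flat piece. An interface parallel to that piece, held by flat boundary conditions, may be rigid. Or the random crystal itself may have a macroscopic region where its surface keeps one lattice height, apart from local excitations. Bodineau, Schonmann and Shlosman \cite{BSS} asked how these properties are related. They posed the question for the droplet of the 3D Ising model, and studied it for the Solid-On-Solid (SOS) surface $\ph$ over an $N\times N$ box, with zero boundary values and volume at least $\lambda N^3$.

Let $n_\ph(l)$ be the number of sites of the box with height at least $l$. The main theorem of \cite{BSS} says that, at low enough temperature, $n_\ph$ falls from almost $N^2$ to almost nothing in two steps. The level in between might be a partly filled monolayer lying on the facet. Two problems about this model were left open. The first concerns the roughening temperature, at which the unconditioned surface stops being rigid.

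\begin{conjecture}[\cite{BSS}, Section 2]\label{conj}
The function $n_\ph$ has a jump of order $N^2$ at every temperature below the roughening temperature, and at no temperature above it.
\end{conjecture}

\begin{question}[\cite{BSS}, Sections 2 and 3]\label{quest}
Is the extra monolayer really there?
\end{question}

We prove Conjecture \ref{conj}, and show that there is no facet at the roughening temperature itself. The answer to Question \ref{quest} is no, contrary to what was expected in \cite{BSS}. This holds for every $\lambda>0$ and every temperature below roughening. Moreover, the edge of the microscopic facet converges to the edge of the flat top of the limit shape, and on the facet one sees the rigid Gibbs state. So for the SOS crystal the three senses of faceting coincide. We claim nothing about the Ising droplet.

The earlier results on microscopic facets of the SOS model that we know of need a very low temperature. Ioffe and Shlosman \cite{IS1,IS2} found genuine monolayers on an SOS surface which exchanges particles with the bulk and carries finitely many layers. The top level lines of the surface above a wall are described in \cite{CLMST}. These works rest on cluster expansions and on constrained Wulff problems like that of \cite{SS}; see the survey \cite{IV}. The relation between macroscopic facets and the step free energy goes back to \cite{BFM,M}. Our work depends on two results valid at all temperatures: the strict convexity of the surface tension, due to Sheffield \cite{Sh}, and the sharpness of the roughening transition, due to Lammers \cite{L}. A relation between the mass and the surface tension, in the spirit of our Lemma \ref{cheeger} and Proposition \ref{equiv}, is the subject of \cite{DL}.

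Here is why the monolayer is absent. The curved part of the crystal is a reservoir, which takes or gives volume at a price $q/N$ per site; $q$ is the Lagrange multiplier of the macroscopic problem. A layer that covers the entire facet costs exactly as much as its volume is worth. Every smaller layer costs strictly more. So it is always cheaper to hand the material of an incomplete layer over to the curved part.

Two new arguments are needed to prove this. First, large deviations give the price $q/N$ only for volumes of order $N^3$, and we need it for a fraction of one layer. We let two crystals exchange layers three times, with three different horizontal shifts, chosen so that the changes of the boundary values cancel. The volumes that can be exchanged at no cost form a closed subgroup of $\R$, and the curvature of the limit shape prevents it from being discrete. Second, we need the sharp cost of a level line without a cluster expansion. We obtain it from an exact inequality, Lemma \ref{step}.

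\section{Statement of the Main Result}

Fix $\beta,\lambda>0$ and put $r=e^{-\beta}$. The constants $c,C>0$ may depend on them. For a finite $D\subset\Z^2$, let $Q_D$ be the law on functions $\ph:\Z^2\to\Z$ vanishing off $D$ with weights
\[
r^{H(\ph)},\qquad H(\ph)=\sum_{xy}|\ph_x-\ph_y|,
\]
where the sum runs over the nearest neighbor edges meeting $D$. Let $V(\ph)=\sum_x\ph_x$, $\Lambda_N=\{1,\dots,N\}^2$ and $Q_N=Q_{\Lambda_N}$. The crystal has the law
\[
P_N=Q_N(\,\cdot\mid V\ge\lambda N^3).
\]
An event is \emph{typical} if its probability tends to $1$ as $N\to\infty$. Connectivity refers to nearest neighbors, and diameters to the sup norm.

We identify a site with the unit square centered at it, and rescale $\Lambda_N$ onto $\Omega=(-\frac12,\frac12)^2$. The function $\ph^N$ equals $\ph_x/N$ on the image of $x$. For $E\subset\R^2$, $E_N$ is the set of sites whose centers are mapped into $E$.

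The model is \emph{rigid} if $\sup_DQ_D[\ph_0^2]<\infty$. There is $\beta_r\in(0,\infty)$ such that this happens exactly for $\beta>\beta_r$ \cite{FrSp,LO,L}. The sharpness theorem of \cite{L} states that for $\beta>\beta_r$ the measures $Q_D$ converge locally, as $D\uparrow\Z^2$, to an ergodic Gibbs measure $\mu$, that $\ph_0$ has exponential tails under $\mu$, and that
\begin{equation}\label{lam}
\mu[\sgn\ph_x\sgn\ph_y]\le Ce^{-c|x-y|}.
\end{equation}

Let $Z_n(\theta)$ be the partition function in $\Lambda_n$ with boundary values $\lfloor\theta\cdot x\rfloor$. The surface tension is
\[
\sigma(\theta)=\lim_{n\to\infty}n^{-2}\ln\big(Z_n(0)/Z_n(\theta)\big),\qquad\theta\in\R^2 .
\]
It has the symmetries of the square, and it is strictly convex for every $\beta$ (\cite{Sh}, Chapter 8; see Chapter 6 there for the equivalence of its definitions). For $w\in BV(\R^2)$ write $\D w=\nabla w\,dx+\D^sw$, and set
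\[
J(w)=\int\sigma(\nabla w)\,dx+\beta|\D^sw|_1 ,
\]
where $|\cdot|_1$ is the sum of the total variations of the two components. Put $J=\infty$ off $BV$. For standard facts on $BV$ we refer to \cite{AFP}. All minima below are over functions vanishing off $\Omega$.

\begin{theorem}[Limit Shape]\label{shape}
For every $\beta$ and $\lambda$, the functional $J$ has a unique minimizer $u$ with $\int u=\lambda$. It is bounded, and $\ph^N\to u$ in $L^1$, in $P_N$-probability.
\end{theorem}

Let $M=\operatorname{ess\,sup}u$. The \emph{macroscopic facet} $F$ is the largest open set on which $u=M$ almost everywhere.

\begin{theorem}[No Facet]\label{rough}
Let $\beta\le\beta_r$. Then each set $\{x\in\Omega:u(x)=t\}$ has zero area, and $N^{-2}\max_l\,(n_\ph(l)-n_\ph(l+1))\to0$ in probability.
\end{theorem}

\begin{theorem}[First Facet]\label{facet}
Let $\beta>\beta_r$. Then $F$ is nonempty and star-shaped about $0$, with Lipschitz boundary. Using some auxiliary randomness, one can define a level $L$ and a simply connected set $\Phi\subset\Lambda_N$, with $\ph<L$ at all outer neighbors of $\Phi$, such that $L/N\to M$ in probability and the following events are typical for every $\eta\in(0,1)$ and every bounded local function $f$:
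\begin{itemize}
\item[(i)] $((1-\eta)F)_N\subset\Phi\subset((1+\eta)F)_N$;
\item[(ii)] every connected component of $\{\ph>L\}$, and of $\{\ph<L\}\cap\Phi$, has diameter at most $\eta N$;
\item[(iii)] $\big|N^{-2}\sum_{x\in\Phi}f(\ph_{x+\cdot}-L)-|F|\,\mu[f]\big|\le\eta$.
\end{itemize}
\end{theorem}

Statement (ii) rules out a monolayer. Since $u<M$ almost everywhere off $F$, statement (iii) gives the whole profile of the jump:
\begin{equation}\label{jump}
N^{-2}n_\ph(L+k)\to|F|\,\mu(\ph_0\ge k)\quad\text{in probability, for each }k\in\Z .
\end{equation}

In \cite{BSS} the conjecture is phrased through $L_a=\max\{l:n_\ph(l)\ge aN^2\}$ and the ratio $n_\ph(L_a+m)/n_\ph(L_a-n)$. For $\beta\le\beta_r$ this ratio tends to $1$, by Theorem \ref{rough}. For $\beta>\beta_r$, $a<|F|$ and $m,n\ge0$ it is typically at most $C(a)e^{-cm}$, by (\ref{jump}). This proves Conjecture \ref{conj}.

We will also see that $|F|\ge(1-\beta^{-1}\ln3)^2$ for large $\beta$, while $\mu(\ph_0=0)\to1$ as $\beta\to\infty$ by the Peierls argument. So for a suitable $a=a(\beta)\to0$, typically $L_a=L$ and $n_\ph(L_a)\ge(1-a)N^2$. In the language of \cite{BSS}, already the First Facet is large.

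Finally, the No Hairs theorem of \cite{BSS} holds up to the roughening temperature.

\begin{theorem}[No Hairs]\label{hairs}
Let $\beta>\beta_r$. There is $C$ such that typically $\ph\le L+C\ln N$ everywhere, and $\ph\ge L-C\ln N$ on $\Phi$.
\end{theorem}

We use one more outside result, a case of Theorem 1.3 of Halikias, Klartag and Slomka \cite{HKS}. For each $x$ in a finite set $X$, let $t_x:\Z\to\Z$ have increments in $\{0,1\}$. For $\ph,\ph'\in\Z^X$ put $T_x=\ph'_x+t_x(\ph_x-\ph'_x)$ and $T'=\ph+\ph'-T$. Then, for nonnegative functions on $\Z^X$,
\begin{equation}\label{hks}
f_1(\ph)f_2(\ph')\le f_3(T)f_4(T')\ \ \forall\ph,\ph'
\quad\Longrightarrow\quad
\textstyle\sum f_1\sum f_2\le\sum f_3\sum f_4 .
\end{equation}
If $t_x=t_y$, then $T_x-T_y$ lies between $\ph_x-\ph_y$ and $\ph'_x-\ph'_y$. Hence
\begin{equation}\label{edge}
|T_x-T_y|+|T'_x-T'_y|\le|\ph_x-\ph_y|+|\ph'_x-\ph'_y| .
\end{equation}

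\section{The macroscopic crystal}

In this section $\beta$ is arbitrary. Since $\sigma$ grows only linearly, the crystal might have vertical walls, and some care is needed.

\subsection{Large deviations}

The entropy $\Sigma(\theta)=\beta|\theta|_1-\sigma(\theta)$ satisfies
\begin{equation}\label{ent}
\ln\big(1+\min(|\theta_1|,|\theta_2|)\big)-C\le\Sigma(\theta)\le\ln(1+|\theta|_1)+C .
\end{equation}
Indeed, if $\theta_1,\theta_2\ge k$, the $(k+1)^{n^2}$ configurations $\lfloor\theta\cdot x\rfloor+\omega_x$ with $0\le\omega_x\le k$ are monotone along rows and columns. So they have the minimal energy $|\theta|_1n^2+O(n)$. For the upper bound, write $r^H=e^{-(\beta-\eps)H}e^{-\eps H}$ with $\eps=\beta/(1+|\theta|_1)$. Keeping only the edges of a spanning tree gives $\sum e^{-\eps H}\le(C/\eps)^{n^2}$.

Thus the subgradients of $\sigma$ lie in $[-\beta,\beta]^2$, and $\Sigma$ is concave and nondecreasing on $[0,\infty)^2$. The functional $J(w)=\beta|\D w|_1-\int\Sigma(\nabla w)$ is convex and lower semicontinuous in $L^1$. If $\rho_t$ is a mollifier of radius $t$, then $J(w*\rho_t)\le J(w)$, and so $J(w*\rho_t)\to J(w)$.

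\begin{proposition}\label{ldp}
Under $Q_N$, the functions $\ph^N$ satisfy a large deviation principle in $L^1(\Omega)$, with speed $N^2$ and good rate function $J$.
\end{proposition}

\begin{proof}
The spanning tree bound gives
\begin{equation}\label{tight}
Q_N(H\ge KN^2)\le(Cr^{K/2})^{N^2}.
\end{equation}
As $H=N^2|\D\ph^N|_1$, the laws are exponentially tight. So every subsequence has a further one along which the principle holds with some rate function $I$ (\cite{DZ}, Lemma 4.1.23). We show that $I=J$.

Let $w$ be smooth and vanish off $\Omega$, and let $w_x$ be the value of $Nw$ at the site $x$. Freeze $\ph_x=\lfloor w_x\rfloor$ on a grid of mesh $n$. Each cell then has boundary values within $O(1)$ of affine ones, and the mean of $|\ph_x-w_x|$ is at most $C(n)$. Letting $N\to\infty$ and then $n\to\infty$, we get $I(w)\le J(w)$.

Conversely, if $\|\ph^N-w\|_1<\eps$, then the sum of $|\ph_x-w_x|$ over some grid of mesh $\lfloor sN\rfloor$ is at most $C\eps N^2/s$. There are $e^{o(N^2)}$ choices of the grid and of the heights on it. Replacing the boundary values of the cells by affine ones changes the logarithm of the product of their partition functions by $O(\eps/s+s)N^2$. The incomplete cells contribute $O(s)N^2$. Hence $I(w)\ge J(w)$.

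For general $w$, shrinking the support and mollifying gives $I(w)\le J(w)$. For the converse, enlarge the box by $\lceil tN\rceil$ on each side, and let $I_t$ be the corresponding rate function, along a further subsequence. It is convex, by (\ref{hks}) and (\ref{edge}) with $t_x(d)=\lfloor d/2\rfloor$. Translating configurations shows that $I_t(w(\cdot-y))\le I(w)+Ct$ for $|y|\le t$. Therefore $J(w*\rho_t)\le I_t(w*\rho_t)\le I(w)+Ct$. Now let $t\to0$.
\end{proof}

The function $j(\lambda)=\min\{J(w):\int w=\lambda\}$ is convex, with $j(0)=0$ and $0<j(\lambda)\le J(\lambda1_\Omega)=4\beta\lambda$. Define the \emph{pressure} and the cost of volume by
\[
q=j'(\lambda+)\in(0,4\beta],\qquad G(v)=-\ln Q_N(V\ge v).
\]
Call a sequence $v=v_N$ \emph{admissible} if $v_N/N^3\to\lambda$. For such a sequence $G(v)/N^2\to j(\lambda)$, and under $Q_N(\cdot\mid V\ge v)$ the function $\ph^N$ concentrates near the minimizers for $j(\lambda)$. All of these minimize $J_q(w)=J(w)-q\int w$.

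\subsection{The minimizer}

Call a function \emph{bell-shaped} if it has the symmetries of the square and, for each nonzero $e\in\{-1,0,1\}^2$, is nonincreasing in the direction $e$ on $\{x\cdot e>0\}$. We use the same word for sets, through their indicators. The axes and the diagonals cut the plane into eight octants. A bounded bell-shaped set of positive area agrees almost everywhere with an open set $E$ such that $s\overline E\subset E$ for $0\le s<1$. In the union of any two adjacent octants, $\partial E$ is a $1$-Lipschitz graph in the direction of their common side. We always take this version of the set.

The next statement completes the proof of Theorem \ref{shape}, for all admissible sequences.

\begin{proposition}\label{unique}
We have $q<4\beta$. The functional $J_q$ has a unique minimizer $u$, which is nonnegative, bounded and bell-shaped.
\end{proposition}

\begin{proof}
\emph{Bounds.} A minimizer $u$ is nonnegative, since otherwise $u_+$ does better. For $w=(u-t)_+$, comparison with $u\wedge t$ gives
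\[
\tfrac\beta2|\D w|_1-C|\{u>t\}|\le J(w)\le q\textstyle\int w\le q\,|\{u>t\}|^{1/2}|\D w|_1 .
\]
So $y(t)=\int(u-t)_+$ satisfies $y\le C(-y')^{3/2}$ for large $t$. It therefore vanishes eventually, and $u$ is bounded.

\emph{Extremal minimizers.} By mollification, $J(w\vee w')+J(w\wedge w')\le J(w)+J(w')$. So the minimizers form a lattice, and the one with least integral is the smallest. If $q<4\beta$ there is also a largest one, because $|\D w|_1\ge4\int|w|$ makes $J_q$ coercive.

Let $R$ be the reflection in $\{x\cdot e=a\}$, $a\ge0$. Replace a minimizer $u$ by $u\wedge(u\circ R)$ on $\{x\cdot e>a\}$ and by $u\vee(u\circ R)$ elsewhere. The result vanishes off $\Omega$, has the same integral, and has no larger $J$. So it is a minimizer. If $u$ is the smallest or the largest minimizer, it follows that $u\le u\circ R$ on $\{x\cdot e>a\}$. Hence such a $u$ is bell-shaped.

\emph{The bound on $q$.} Suppose $q=4\beta$. Adding $1_\Omega$ to the smallest minimizer gives a bell-shaped minimizer $u$ with $m=\operatorname{ess\,inf}_\Omega u\ge1$. Let $\ell(x)=1-x_1-x_2$, and put $w=u\wedge(m-1+\ell/s)$ on $\Omega$. For small $s$, the set $T=\{w<u\}$ lies between the corner triangles $\{\ell<s\}$ and $\{\ell<2s\}$. Both functions are monotone in the quadrant, so $|\D w|_1=|\D u|_1$. Since $u\to m$ at the corner, $\int_T|\nabla u|_1=o(s)$. By (\ref{ent}) and Jensen's inequality,
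\[
J_q(w)-J_q(u)\le|T|\big[\ln(1+o(1/s))-\ln(1/s)+C\big]<0
\]
for small $s$. This is a contradiction.

\emph{No slanted walls.} Let $u$ be a bell-shaped minimizer. In the octant $O=\{0<x_2<x_1\}$ write $-\D u=a\,dx+\zeta$ with $\zeta$ singular. Then $a_1,a_2\ge0$ and $\zeta_1\ge\zeta_2\ge0$. We claim that $\zeta_2=0$.

A horizontal contraction of $u*\rho_t$ by the factor $1+2t$ makes it vanish off $\Omega$, and changes $J_q$ by $O(t)$. Hence
\[
\int\big[\sigma(\D u)*\rho_t-\sigma(\D u*\rho_t)\big]=J(u)-J(u*\rho_t)\le Ct,
\]
where $\sigma(\D u)$ is the measure whose total mass defines $J(u)$. The integrand is nonnegative. Let $O'$ be an open set with compact closure in $O$, and put $a^t=a*\rho_t$, $\zeta^t=\zeta*\rho_t$. On $O'$ the integrand is at least $\Sigma(a^t+\zeta^t)-\Sigma(a^t)$. By (\ref{ent}) it is at least $\ln K-C$ on
\[
B_t=\{x\in O':\zeta_2^t\ge K(1+|a^t|_1)\}.
\]
As $\zeta_2$ is singular, $\liminf_{t\to0}\int_{O'}(\zeta^t_2-K(1+|a^t|_1))_+\ge\zeta_2(O')$. As $u$ is bounded, $\zeta^t_2\le C/t$. So $\liminf|B_t|/t\ge\zeta_2(O')/C$, whatever $K$ is. Letting $K\to\infty$ proves the claim.

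\emph{Uniqueness.} Let $d$ be the difference of the largest and the smallest minimizers, and $w$ their mean. By strict convexity, $\nabla d=0$ almost everywhere. By the claim and symmetry, $d(x)=f(|x|_\infty)$, where $f'$ is a singular measure and $f=0$ beyond $\frac12$. If $d\ne0$, then $\psi(x)=|f'|\big([\,|x|_\infty\vee\eps,\infty)\big)$ is nonzero for small $\eps$. Each $\D_i\psi$ has the sign of $\D_iw$, and $|\D_i\psi|\le|\D_id|\le2|\D^s_iw|$. Therefore
\[
J_q(w-\tfrac12\psi)-J_q(w)=-\tfrac\beta2|\D\psi|_1+\tfrac q2\textstyle\int\psi\le-\tfrac12(4\beta-q)\int\psi<0 .
\]
This is impossible, so $d=0$.
\end{proof}

In particular $F=\{u=M\}$ up to a null set, and $F$ is bell-shaped or empty. Let $\pi$ be the law of $\nabla u(x)$ for $x$ uniform in $\Omega$. It has the symmetries of the square. The next lemma says that the crystal is really curved.

\begin{lemma}\label{slopes}
The support of $\pi$ contains every $\theta$ with $|\theta|_1<M$.
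\end{lemma}

\begin{proof}
Take the lowest plane of slope $\theta$ above $u$ on $\Omega$, and lower it by $t$. For small $t$ the resulting affine function $p$ is positive on $\Omega$. Let $w=(u-p)_+1_\Omega$ and $T=\{w>0\}$, so that $|T|>0$ and $w\le t$. Let $\xi$ be a subgradient of $\sigma$ at $\theta$. Since $\int\xi\cdot\D w=0$ and $|\xi|_\infty\le\beta$,
\begin{align*}
qt|T|\ge J(u)-J(u-w)&=\int_T[\sigma(\nabla u)-\sigma(\theta)]+\beta|\D^sw|_1\\
&\ge\int_T[\sigma(\nabla u)-\sigma(\theta)-\xi\cdot(\nabla u-\theta)].
\end{align*}
If $\theta$ were outside the support, the last integrand would exceed a positive constant, by strict convexity. This is absurd for small $t$.
\end{proof}

\subsection{The step free energy}

Let $\Gamma$ be a finite subgraph of the dual lattice. Let $Z_\Gamma(m)$ be the sum of $r^{\sum_e|n_e|}$ over the integer flows $n$ on $\Gamma$ with divergence $m$. The rotated gradient of a height function is such a flow. By Fourier transform, $Z_\Gamma(m)/Z_\Gamma(0)=\langle\cos(m\cdot\vartheta)\rangle_\Gamma$ for rotators $\vartheta$ with the edge weight
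\[
\sum_kr^{|k|}e^{ik(\vartheta_x-\vartheta_y)}=(1-r^2)\exp\Big(2\sum_{k\ge1}\frac{r^k}k\cos k(\vartheta_x-\vartheta_y)\Big).
\]
So this ratio is at most $1$. By Ginibre's inequality \cite{G}, the functions $\cos(m\cdot\vartheta)$ are positively correlated, and the ratio increases with $\Gamma$.

Put $g_\Gamma(x,y)=\langle\cos(\vartheta_x-\vartheta_y)\rangle_\Gamma$ and $g=\sup_\Gamma g_\Gamma$. Then $g_\Gamma(x,z)\ge g_\Gamma(x,y)g_\Gamma(y,z)$. To see this, fix $\vartheta_y=0$ and apply Ginibre's inequality to $\langle\cos\vartheta_x\cos\vartheta_z\rangle$. The term $\langle\sin\vartheta_x\sin\vartheta_z\rangle$ is nonnegative, because given $|\vartheta|$ the signs form an Ising ferromagnet. Hence the \emph{step free energy}
\[
\nu(z)=-\lim_nn^{-1}\ln g(x,x+nz)
\]
extends to a seminorm on $\R^2$, and $g(x,y)\le e^{-\nu(y-x)}$. It has the symmetries of the square, so it is either zero or a norm. A unit flow from $x$ to $y$ contains a path, and subtracting that path shows that $\nu\ge(\beta-\ln3)|\cdot|_1$. By chaining, for each $\eps>0$ there is $K$ such that
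\begin{equation}\label{strip}
g_\Gamma(x,y)\ge K^{-1}e^{-\nu(y-x)-\eps|y-x|}
\end{equation}
whenever $\Gamma$ contains the $K$-neighborhood of the segment $[x,y]$.

Let $\Per(E)$ be the integral of $\nu(\text{normal})=\nu(\text{tangent})$ over the reduced boundary of $E$.

\begin{lemma}\label{cheeger}
If $u$ is constant on an open set $U\subset\Omega$, then $\int\nu(\nabla\psi)\ge q\int\psi$ for all $\psi\in C_c^\infty(U)$. Consequently $\Per(E)\ge q|E|$ for all $E\subset F$.
\end{lemma}

\begin{proof}
The ratio $Z_n(t\theta)/Z_n(0)$ has the form $Z_\Gamma(m)/Z_\Gamma(0)$, with opposite unit charges at the two ends of each line $\{t\theta\cdot x=k\}$, $k\in\Z$, crossing the box. The total length of these lines is $t|\theta|n^2+O(n)$. For small $t$ we can surround them by disjoint wide strips and delete all other edges. Then (\ref{strip}) gives $\lim_{t\downarrow0}\sigma(t\theta)/t\le\nu(\theta)$; the pieces of the lines near the boundary cost only $O(n)$. Now divide the inequality $\int\sigma(t\nabla\psi)=J(u+t\psi)-J(u)\ge qt\int\psi$ by $t$. For the last statement, shrink $E$ and mollify its indicator.
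\end{proof}

\section{Proof of the First Facet theorem}

The proof compares two prices. In Subsection \ref{sprice} we show that the crystal as a whole acquires a volume $wN^2$ at the cost $qwN+o(N)$. In Subsections \ref{ssteps}--\ref{slarge} we show that it is strictly more expensive to store this volume on top of the crystal, unless a complete layer of shape $F$ is formed. The two estimates are combined in Subsection \ref{send}.

\subsection{The price of volume}\label{sprice}

Raising the heights in a square, or repeatedly in the whole box, gives as in \cite{BSS}
\begin{equation}\label{crude}
0\le G(v+k)-G(v)\le C(\sqrt k+k/N),\qquad k\ge1 .
\end{equation}
We need the sharp constant. Write $\Delta_w(v)=G(v+wN^2)-G(v)$.

\begin{proposition}\label{price}
For every $w\in\R$ and every admissible $v$, $\ \Delta_w(v)=qwN+o(N)$.
\end{proposition}

Let $\mathcal G$ be the set of $w$ such that $\Delta_w(v)-\Delta_w(v')=o(N)$ for all admissible $v,v'$. It is a subgroup of $\R$, and it is closed by (\ref{crude}).

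\begin{lemma}\label{exchange}
Let $a,b>0$ be such that the lines $\theta_1=a$, $\theta_2=b$ and $\theta_1/a+\theta_2/b=1$ are $\pi$-null. Then
\[
\varkappa=\pi(\theta_1>a)+\pi(\theta_2>b)-\pi(\theta_1/a+\theta_2/b>1)\in\mathcal G .
\]
\end{lemma}

\begin{proof}
\emph{Choice of parameters.} Fix admissible $v,v'$ and a small $t>0$. Let $U_x$ be $N$ times the mean of $u$ over the image of the site $x$. For an integer $k\in[tN,2tN]$ put $m_1=\lfloor k/a\rfloor$ and $m_2=\lfloor k/b\rfloor$. Consider four lines of $\Lambda_N$: the columns $m_1$ and $N+1-m_1$, and the rows $m_2$ and $N+1-m_2$.

Call $\ph$ \emph{good} if $|\ph_x-U_x|\le\eps_NN$ at all but $\eps_NN^2$ sites of the box, and at all but $\eps_NN$ sites of the four lines. By Theorem \ref{shape} and averaging over $k$, we can choose $k$ and $\eps_N\to0$, with $\eps_NN\to\infty$, so that $\ph$ is good with probability at least $\frac12$ under both $Q_N(\cdot\mid V\ge v)$ and $Q_N(\cdot\mid V\ge v')$. Averaging once more, we choose an integer $h\in[k,(1+t)k]$ so that only $o(N)$ sites of the four lines have $|U_x-h|\le2\eps_NN$. Since $u$ is bell-shaped, the sets
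\[
I_1=\{i:U_{(N+1-m_1,i)}>h\},\qquad I_2=\{i:U_{(i,N+1-m_2)}>h\}
\]
are intervals.

\emph{One transfer.} Let $z$ be one of $(m_1,0)$, $(0,m_2)$, $(m_1,m_2)$. Let $\ph,\ph'$ be configurations which, boundary values included, differ from good ones by at most $2$ at each site. Put
\[
B=\Lambda_N\cap(\Lambda_N-z),\qquad Y=\{x\in B:\ph_x-\ph'_{x+z}>h\}.
\]
Let $W$ be the union of the strip $[N+1-m_1,N+1]\times I_1$, taken if $z_1>0$, and the strip $I_2\times[N+1-m_2,N+1]$, taken if $z_2>0$. Let $W_0=W\setminus\Lambda_N$; it consists of boundary sites. Define
\[
\tilde\ph=\ph-1_Y-1_W,\qquad\tilde\ph'=\ph'+1_{Y+z}+1_{W_0}.
\]
Thus $\ph$ gives a layer to $\ph'$, and their boundary values change by the deterministic amounts $\mp1_{W_0}$. We claim that
\begin{equation}\label{transfer}
H(\tilde\ph)+H(\tilde\ph')\le H(\ph)+H(\ph')+CtN .
\end{equation}

Pair each edge of the first system that meets $B$ with its shift by $z$ in the second. Inside $B$ we have applied the rule $t_x(d)=d-1_{\{d>h\}}$, so (\ref{edge}) holds there. Next let $x$ be an outer neighbor of $B$.
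\begin{itemize}
\item Suppose $z_1>0$ and $x=(N+1-m_1,i)$ is on the right of $B$. Then $x+z$ is a boundary site. With $o(N)$ exceptions, $\ph_x-\ph'_{x+z}>h$ exactly when $i\in I_1$. We lowered $\ph_x$ if $i\in I_1$, and raised $\ph'_{x+z}$ if $i+z_2\in I_1$. As $I_1$ is an interval, this follows the same rule with $O(tN)$ exceptions. The top of $B$ is similar if $z_2>0$.
\item In all other cases $x$ is a boundary site, and $x+z$ is a boundary site or lies on one of the four lines. Since $U\ge0$, we have $\ph_x-\ph'_{x+z}\le h$ with $o(N)$ exceptions. We changed neither height, which again follows the rule.
\end{itemize}
Among the unpaired edges, only $O(tN)$ change their gradient, all near the ends of the strips. This proves (\ref{transfer}).

The difference quotients of a $BV$ function converge in measure to those given by $\nabla u$. Therefore, for any $\eps>0$, if $t$ is small and $N$ is large, $|Y|/N^2$ is within $\eps$ of $\pi(\theta_1>a)$, $\pi(\theta_2>b)$ or $\pi(\theta_1/a+\theta_2/b>1)$, according to the choice of $z$.

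Now let $\ph,\ph'$ range over two sets $\mathcal A,\mathcal A'$ of such configurations, each with fixed boundary values. Let $\tilde{\mathcal A},\tilde{\mathcal A}'$ be the sets of all resulting $\tilde\ph,\tilde\ph'$, and write $Z(\cdot)$ for the sum of $r^H$ over a set. We apply (\ref{hks}), matching $x\in B$ with $x+z$. The remaining sites are matched arbitrarily, with $t_x(d)=d$; the subtraction of $1_W$ is only a change of variables. We get
\[
Z(\mathcal A)Z(\mathcal A')\le e^{CtN}Z(\tilde{\mathcal A})Z(\tilde{\mathcal A}').
\]

\emph{Three transfers.} Start from the good configurations with $V\ge v$ and with $V\ge v'$. Let the first crystal give a layer to the second with $z=(m_1,0)$, and another with $z=(0,m_2)$. Then let the second give a layer to the first with $z=(m_1,m_2)$. The last set $W_0$ is the disjoint union of the first two, so all boundary values are back at zero. Hence
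\[
G\big(v-(\varkappa+\eps')N^2\big)+G\big(v'+(\varkappa-\eps')N^2\big)\le G(v)+G(v')+CtN ,
\]
with $\eps'=3\eps+Ct$. Letting $t,\eps\to0$ and using (\ref{crude}), we obtain $\Delta_\varkappa(v')\le\Delta_\varkappa(v-\varkappa N^2)+o(N)$. Here $v'$ and $v-\varkappa N^2$ are arbitrary admissible sequences, so $\varkappa\in\mathcal G$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{price}]
Suppose that $\mathcal G\ne\R$, so that $\mathcal G$ is discrete. Let $\pi_1,\pi_2$ be the projections of $\pi$ onto the two axes, viewed as measures on $\R^2$, and let $\pi_0$ be the unit mass at the origin. The signed measure $\tilde\pi=\pi-\pi_1-\pi_2+\pi_0$ has total mass zero, and it gives the mass $-\varkappa$ to $\{\theta_1/a+\theta_2/b>1\}$. By Lemma \ref{exchange} and symmetry, almost every half-plane has its mass in $\mathcal G$. So in almost every direction, the projection of $\tilde\pi$ is a finite sum of atoms with masses in $\mathcal G$.

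In all but countably many directions, the atomless part of $\tilde\pi$ has an atomless projection, and distinct atoms have distinct projections. Thus almost every projection of the atomless part vanishes, and by Fourier transform this part is zero. The atoms have masses in $\mathcal G$, so there are finitely many of them. But $\tilde\pi=\pi$ off the axes, which contradicts Lemma \ref{slopes}. Hence $\mathcal G=\R$.

It suffices to treat $w>0$. If $k_N/N\to0$ slowly enough, Proposition \ref{ldp} gives
\[
\sum_{i<k_N}\Delta_w(v+iwN^2)=G(v+k_NwN^2)-G(v)=(q+o(1))\,k_NwN .
\]
Any choice of $i=i_N<k_N$ yields an admissible sequence. So all terms of the sum equal $\Delta_w(v)+o(N)$, uniformly.
\end{proof}

\subsection{Islands and steps}\label{ssteps}

We use the reflection construction of \cite{Sh,CP,L}. Attach independent uniform variables $\omega_e\in[0,1]$ to the edges. An edge $e=xy$, or its dual, is \emph{$l$-cut} if
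\[
\omega_e\le r^{|\ph_x-l|+|\ph_y-l|-|\ph_x-\ph_y|}.
\]
The weight of an $l$-cut edge factorizes as $r^{|\ph_x-l|}r^{|\ph_y-l|}$, so it acts on both ends as a boundary value $l$. If an edge is not $l$-cut, both its heights lie strictly on the same side of $l$.

A \emph{domain} is a finite set $D$ with connected complement; $D$ itself need not be connected. The duals of the edges meeting $D$ form the graph $D^*$. Under $Q_D$, let $D'$ be the set of sites that cannot be reached from $D^c$ along edges that are not $1$-cut. This is again a domain. We call its components \emph{islands}, and their boundaries \emph{contours}. We have $\ph\le0$ off $D'$. Given $D'$ and the heights off $D'$, the field $\ph-1$ on $D'$ has the law $Q_{D'}$.

Iterating, with new variables $\omega$ each time, gives domains $D=D_0\supset D_1\supset\cdots$. Let $\mathcal F_l$ be generated by $D_1,\dots,D_l$ and the heights off $D_l$. For $l\ge1$ we have $\ph<l$ off $D_l$, and given $\mathcal F_l$ the field $\ph-l$ on $D_l$ has the law $Q_{D_l}$.

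An oriented dual edge is a \emph{step} if it is $1$-cut and the height on its right is at most $0$. A step is also $0$-cut. If $a$ and $b$ are its left and right heights, its weight is
\begin{equation}\label{stepw}
r^{|a-1|}\cdot r\cdot r^{|b|}.
\end{equation}
Each contour is a simple closed path of steps.

Let $R$ be a closed rectangle with corners in the dual lattice, let $x\ne y$ be dual vertices on $\partial R$, and let $\Gamma$ be the part of $D^*$ in $R$. By a path we mean a simple path from $x$ to $y$ in $\Gamma$; assume that there is one. A path divides the sites adjacent to $\Gamma$ into those on its left and those on its right. Call the sites of $D\cap R$ free, and fix all other heights. Two paths can enclose only free sites, because $D^c$ is connected. So each fixed site lies on the same side of all paths.

Let $Z$ be the partition function of the free sites, with the edges of $\Gamma$. Let $Z^\flat$ and $\mathbb E^\flat$ be the partition function and the expectation after the fixed heights on the left are lowered by one. If the path $\alpha$ is weakly to the left of $\alpha'$, let $\Gamma(\alpha,\alpha')$ consist of these paths and all edges between them. In the lowered system put $\mathfrak g=g_{\Gamma(\alpha,\alpha')}(x,y)$, where $\alpha$ and $\alpha'$ are the leftmost and the rightmost $0$-cut paths. Put $\mathfrak g=0$ if there is no $0$-cut path.

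\begin{lemma}\label{step}
$Z(\text{there is a path of steps})\le Z^\flat\,\mathbb E^\flat[\mathfrak g]\le Z$.
\end{lemma}

\begin{proof}
Given that a path is cut, whether it is the leftmost such path depends only on the edges strictly to its left, and similarly on the right. Hence the event that $\alpha,\alpha'$ are the extreme $0$-cut paths has, in the lowered system, the weight
\[
Z^{\rm left}(\alpha)\,Z_{\Gamma(\alpha,\alpha')}(0)\,Z^{\rm right}(\alpha').
\]
The first factor is the sum over everything to the left of $\alpha$, including the left halves of the weights of the edges of $\alpha$. The last factor is defined in the same way. So
\begin{equation}\label{three}
Z^\flat\,\mathbb E^\flat[\mathfrak g]=\sum_{\alpha,\alpha'}Z^{\rm left}(\alpha)\,Z_{\Gamma(\alpha,\alpha')}(1_x-1_y)\,Z^{\rm right}(\alpha').
\end{equation}
The middle factor is now the partition function of the sites between the paths, with boundary values $1$ along $\alpha$ and $0$ along $\alpha'$, times $r$ for each common edge.

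Raise the heights to the left of $\alpha$ by one. The term $(\alpha,\alpha')$ of (\ref{three}) becomes the weight, in the original system, of the event that $\alpha$ is the leftmost $1$-cut path and $\alpha'$ is the rightmost $0$-cut path, except that the common edges carry the weight (\ref{stepw}). The true weight of a common edge is $\min(r^{|a-1|+|b-1|},r^{|a|+|b|})$. This is at least (\ref{stepw}), with equality if $b\le0$. The events are disjoint, so the second inequality follows.

A path of steps lies weakly between the leftmost $1$-cut path and the rightmost $0$-cut path. So it contains all their common edges, and $b\le0$ on these. This gives the first inequality.
\end{proof}

\begin{corollary}\label{bk}
Let $D$ be a domain, $R_1,\dots,R_n$ disjoint rectangles, and $x_i,y_i\in\partial R_i$. Then
\[
Q_D(\text{each $R_i$ contains a path of steps from $x_i$ to $y_i$})\le e^{-\sum_i\nu(y_i-x_i)}.
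\]
\end{corollary}

\begin{proof}
Fix the heights outside the rectangles, and apply Lemma \ref{step} in each of them, with $\mathfrak g\le e^{-\nu(y_i-x_i)}$. Then sum over the outside heights. The lowered configurations correspond to the sourceless flows on $D^*$ minus a unit flow along a fixed path in each $R_i$. So their total weight is $Z_{D^*}(m)$ for a fixed $m$, which is at most $Z_{D^*}(0)$.
\end{proof}

\subsection{Estimates on the small contours}

A \emph{cluster} $\mathcal C$ is a component of $D$ for the edges that are not $0$-cut. Let $\mathcal C_x$ be the cluster of $x$, and $\|\mathcal C\|=\sum_{x\in\mathcal C}|\ph_x|$. Given $|\ph|$ and the clusters, the signs of the nonzero clusters are independent and symmetric. A positive cluster lies in one island.

Given $\mathcal C_x$ and the heights on it, the rest has the law $Q_{D\setminus\mathcal C_x}$. If $x$ is adjacent to $D^c$, then $D\setminus\mathcal C_x$ is a domain. Revealing the clusters one by one from the boundary, we get the following. If $Q_{E}[e^{f(\mathcal C_x)}]\le1+\kappa$ for all domains $E\subset D$ and all $x\in E$, with $\kappa\ge0$, then
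\begin{equation}\label{explore}
Q_D\big[e^{\sum_{\mathcal C}f(\mathcal C)}\big]\le e^{\kappa|D|}.
\end{equation}

\begin{lemma}\label{small}
Suppose $\nu\ne0$. For all domains $D$, sites $x$ and $n\ge1$:
\begin{itemize}
\item[(a)] $Q_D(x\text{ lies in an island of diameter}\ge n)\le Ce^{-cn}$;
\item[(b)] $Q_D[e^{b\sum|\ph_y|}]\le e^{Cb|D|}$ if $\diam D\le n$ and $0\le b\le c/n$;
\item[(c)] $Q_D\big[\prod_{\diam\mathcal C\le n}\cosh(b\|\mathcal C\|)\big]\le e^{Cb^2|D|}$ if $|b|\le c/n$;
\item[(d)] $Q_D[\ph_x^2]\le C$, and $Q_D(\ph_x\ge n)\le Q_D(x\in D_n)\le Ce^{-cn}$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) A contour of diameter $m$ contains a path joining two sides of its bounding rectangle at distance $m$. There are polynomially many choices of the rectangle and the endpoints. Corollary \ref{bk} gives the bound $Ce^{-c_0m}$.

(b) Let $\kappa_k$ be the supremum of $Q_D[\exp(b\sum_{y\in\mathcal C_x}|\ph_y|\wedge k)]-1$ over all $x$ and all domains of diameter at most $n$. A positive cluster in the island $I$ has $\sum\ph_y\wedge k\le|I|+\sum_I|\ph_y-1|\wedge(k-1)$. Islands of diameter at most $K$ have finitely many shapes, and contribute at most $C_Kb$ if $bn\le\beta$. For the others we use (a) and (\ref{explore}):
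\[
\kappa_k\le C_Kb+C\sum_{K<m\le n}e^{-c_0m}\big(e^{(b+\kappa_{k-1})m^2}-1\big).
\]
Fix $K$ so large that the last term is at most $(b+\kappa_{k-1})/2$ whenever $(b+\kappa_{k-1})n\le c_0/2$. As $\kappa_0=0$, induction gives $\kappa_k\le(2C_K+1)b$ if $bn$ is small. Use (\ref{explore}) and let $k\to\infty$.

(c) Let $b>0$. First suppose $\diam D\le2n+1$. For $b\le b'$ we have $\cosh(bt)-1\le(b/b')^2e^{b't}$. In an island of diameter $m$ use this with $b'=c_1/m$, where $c_1$ is small. By (a) and (b),
\begin{equation}\label{cosh}
Q_D[\cosh(b\|\mathcal C_x\|)-1]\le C\sum_me^{-c_0m}(bm/c_1)^2e^{Cc_1m}\le Cb^2 .
\end{equation}
For a general domain, reveal the clusters that are not contained in the square of side $2n+1$ centered at $x$. What remains is a domain inside this square, with zero boundary values. It contains $\mathcal C_x$ if $\diam\mathcal C_x\le n$. So (\ref{cosh}) holds for all domains when restricted to this event, and (\ref{explore}) applies.

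(d) Let $b\to0$ in (\ref{cosh}) to bound $Q_D[\ph_x^2]$. Then $Q_D(x\in D_k)\le2Q_D(\ph_x\ge k)\le\frac12$ for some $k$ independent of $D$. Iterate.
\end{proof}

\begin{proposition}\label{equiv}
$\nu\ne0$ if and only if $\beta>\beta_r$.
\end{proposition}

\begin{proof}
If $\nu\ne0$, the model is rigid by Lemma \ref{small}(d). Conversely, let $\beta>\beta_r$. For $x\neq y$, the mean of $\sgn\ph_x\sgn\ph_y$ under $Q_D$ is the probability that $y\in\mathcal C_x$. So by (\ref{lam}),
\begin{equation}\label{mudecay}
\mu(\mathcal C_0\text{ reaches distance }n/2)\le Ce^{-cn}.
\end{equation}
The field $\ph+1$ is also Gibbs. Its mean is $1$, while its finite clusters have symmetric signs. So with positive $\mu$-probability the origin is joined to infinity by edges that are not $(-1)$-cut for $\ph$.

Let $S$ be a square of side $2n$ around the origin, and $k=\lceil\sqrt n\rceil$. Take four disjoint rectangles of size $(2n-4k)\times2k$, whose long midlines are centered on the four sides of $S$. Let $\mathcal E$ be the event that
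\begin{itemize}
\item the origin is joined to distance $n/2$ by edges that are not $(-1)$-cut;
\item in each rectangle, the two strips of width $k/2$ along its long sides are crossed lengthwise by $0$-cut paths;
\item all edges of the short sides of the rectangles are $0$-cut.
\end{itemize}
The second condition has probability tending to $1$, by (\ref{mudecay}) and planar duality. The sum of $|\ph|$ along the short sides is at most $n^{2/3}$ with probability tending to $1$, and then the third condition costs $e^{-O(n^{2/3})}$. Hence $\mu(\mathcal E)\ge e^{-o(n)}$.

Suppose that $\nu=0$. In each rectangle let $x,y$ be the ends of the midline, with $S$ on the left. On $\mathcal E$ we have $\mathfrak g\ge e^{-o(n)}$, by (\ref{strip}). Raise by one the heights in $S$ outside the rectangles. This changes the weight of the edges outside the rectangles by a factor $e^{O(k)}$, and turns the first condition into the event in (\ref{mudecay}). By the second inequality of Lemma \ref{step}, that event has probability at least $e^{-o(n)}\mu(\mathcal E)$. This contradicts (\ref{mudecay}).
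\end{proof}

For the rest of this section $\beta>\beta_r$, so $\nu$ is a norm, and all domains lie in $\Lambda_N$. Lemma \ref{small}(c) with $n=N$ gives, for any set $S$,
\begin{equation}\label{dev}
Q_D\Big(\sum_{x\in S}\ph_x\le-N^{3/2}\Big)\le Ce^{-c\sqrt N}.
\end{equation}
Given $\delta>0$, call an island, a contour or a cluster \emph{large} if its diameter is at least $\delta N$, and \emph{small} otherwise. Let $A$ be the total area of the large islands, and $V_{\rm out}$ the sum of the heights outside them.

\begin{lemma}\label{out}
For each $p>0$ and all small enough $\delta$, $\ Q_D[e^{pV_{\rm out}/N}]\le C(p)$.
\end{lemma}

\begin{proof}
Let $X$ be the sum of the heights in all small clusters, and $X'$ the sum in those small clusters that lie in large islands. Clusters do not cross contours, and a positive cluster outside the large islands is small. So $V_{\rm out}\le X-X'$.

Let $b=2p/N$. By Lemma \ref{small}(c), $Q_D[e^{bX}]\le C(p)$ if $\delta$ is small. Now condition on the islands, the heights off them, the clusters and $|\ph|$. The signs of the clusters in the islands remain independent, and the boundary value $1$ biases them towards plus. So $Q_D[e^{-bX'}]$ is also bounded by the expectation in Lemma \ref{small}(c). Apply the Cauchy--Schwarz inequality.
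\end{proof}

\subsection{Isoperimetric inequality on the facet}

We show that the inequality of Lemma \ref{cheeger} is strict for every incomplete layer.

\begin{lemma}\label{iso}
If $E\subset F$, $|E|>0$ and $\Per(E)=q|E|$, then $E=F$ up to a null set.
\end{lemma}

\begin{proof}
Call such sets optimal. Their areas are bounded below, since $\Per(E)\ge c|E|^{1/2}$. By compactness there is one of least area, and it is enough to show that it equals $F$. The perimeter is submodular, so the intersection of two optimal sets is optimal or null. Hence two optimal sets of least area that overlap must coincide.

Steiner symmetrization about an axis or a diagonal preserves $F$, inclusions and areas. It does not increase $\Per$, because $\nu$ is invariant under the corresponding reflection. After symmetrizing about both axes, we get an optimal set $E$ of least area that contains a neighborhood of $0$. Its four symmetrizations overlap it, so they equal it. Thus $E$ is bell-shaped.

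The curves $\partial E$ and $\partial F$ must meet, since otherwise a slight dilation of $E$ would violate Lemma \ref{cheeger}. By symmetry they meet in every closed octant. So if $E\ne F$, then within two adjacent octants they contain Lipschitz graphs $f_0<f_1$ over an open interval, with common endpoints. Both graphs minimize
\[
\int\big[\mathsf k(f'(s))-qf(s)\big]\,ds\quad\text{over }f_0\le f\le f_1,
\]
where the convex function $\mathsf k(p)$ is the $\nu$-length of the vector $(1,p)$ in these coordinates. So does $f=(f_0+f_1)/2$, and $\mathsf k$ is affine between $f_0'(s)$ and $f_1'(s)$ for almost every $s$.

The graph $f$ touches neither constraint, so it satisfies the Euler--Lagrange condition: for some constant $a$, the number $a-qs$ is a subgradient of $\mathsf k$ at $f'(s)$ for almost every $s$. Where $f_0'(s)\ne f_1'(s)$, this number is the slope of one of the countably many affine pieces of $\mathsf k$. Hence $f_0'=f_1'$ almost everywhere, and $f_0=f_1$, a contradiction.
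\end{proof}

\subsection{Estimates on the large contours}\label{slarge}

Let $K_N\subset\overline\Omega$ be the rescaled union of the large contours. If $A>0$, it belongs to the space $\mathcal K_\delta$ of nonempty compact subsets of $\overline\Omega$ all of whose components have diameter at least $\delta$. This space is compact in the Hausdorff metric. If $K\in\mathcal K_\delta$ has finite length $\mathcal H^1(K)$, then it is rectifiable (\cite{F}, Chapter 3), and we let $\nu(K)$ be the integral of $\nu(\text{tangent})$ over $K$. Otherwise we put $\nu(K)=\infty$.

\begin{lemma}\label{upper}
Let $K\in\mathcal K_\delta$ and $T<\nu(K)$. Then $K$ has a neighborhood $\mathcal U$ such that $Q_D(K_N\in\mathcal U)\le e^{-TN}$ for all large $N$ and all domains $D\subset\Lambda_N$.
\end{lemma}

\begin{proof}
Fix $T'\in(T,\nu(K))$. Whenever $K_N$ is close to $K$, we will find a bounded number of disjoint rectangles, each crossed by an arc of a contour, such that the $\nu$-distances between the ends of these arcs add up to at least $T'$. There are polynomially many choices of rectangles and endpoints, so Corollary \ref{bk} then finishes the proof.

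If $\mathcal H^1(K)=\infty$, there are finite families of disjoint small squares centered on $K$ whose sides have an arbitrarily large sum. In each square some contour runs from near the center to the boundary. We take the bounding rectangle of this arc, and a subarc crossing it the long way.

Let $\mathcal H^1(K)<\infty$. At almost every point of $K$, the blow-ups of the length measure on $K$ converge to that of a line $\ell$. Each small ball centered on $K$ contains a length at least equal to its radius, so the blow-ups of the set $K$ converge to $\ell$ as well. By the Vitali theorem, for any $\eps>0$ there are finitely many disjoint squares $S$, of sides $s<\delta/2$, such that $K$ is $\eps s$-close to $\ell$ in a neighborhood of $S$, and $\sum\nu(\ell\cap S)\ge\nu(K)-\eps$.

Consider one square, and suppose that $\ell$ has slope at most $1$ in absolute value. If $K_N$ is close enough to $K$, then $K_N\cap S$ stays within $2\eps s$ of $\ell$ and is $C\eps s$-dense along it. Each of its points is joined to $\partial S$ by an arc of one contour, and this arc ends near one of the two ends of $\ell\cap S$. Take the arc from the left end that reaches farthest right, and the arc from the right end that reaches farthest left; one of them may be missing. Their horizontal projections cover that of $S$, up to a length $C\eps s$. So after truncation they cross two disjoint rectangles in $S$, separated by a thin vertical strip. Together they contribute at least $(1-C\eps)\nu(\ell\cap S)$.
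\end{proof}

Fix any sequence $\eps_N\to0$, and let $\mathcal D_N$ be the class of domains $D\subset\Lambda_N$ with $|D\setminus F_N|\le\eps_NN^2$. For $0<\eta\le\frac15$, call an island an \emph{$\eta$-cover} if it contains $((1-\eta)F)_N$. Call it an \emph{$\eta$-facet} if it is, in addition, contained in $((1+\eta)F)_N$. We do not know yet that
\begin{equation}\label{balance}
F\ne\emptyset\quad\text{and}\quad\Per(F)=q|F| .
\end{equation}
If (\ref{balance}) fails, we agree that no island is a cover or a facet.

\begin{lemma}\label{gap}
For each $\eta$ there is $\gamma>0$ such that, for all $\delta>0$ and $0<q'<q$, uniformly in $D\in\mathcal D_N$,
\[
Q_D\big[e^{q'A/N};A>0\big]\to0,\qquad Q_D\big[e^{(q+\gamma)A/N};A>0,\text{ no $\eta$-facet}\big]\to0 .
\]
\end{lemma}

\begin{proof}
Suppose that one of these fails along a sequence of domains, and let $p$ be $q'$ or $q+\gamma$ accordingly. By compactness there is $(K,a)\in\mathcal K_\delta\times[0,1]$ such that it still fails when $(K_N,A/N^2)$ is restricted to any neighborhood of $(K,a)$. By Lemma \ref{upper}, $\nu(K)\le pa$.

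Choose configurations in the event concerned with $(K_N,A/N^2)\to(K,a)$. Along a subsequence, the indicator of the rescaled large islands converges, locally uniformly off $K$, to the indicator of a union $E$ of components of $K^c$. Then $|E|=a$, $E\subset F$ up to a null set, and $\partial E\subset K$. Since $\nu(K)>0$,
\[
0<q|E|\le\Per(E)\le\nu(K)\le p|E| .
\]
This is impossible for $p=q'$.

Suppose that the second statement fails for a sequence $\gamma_n\to0$, with some $\delta_n$. Let $(K^n,E^n)$ be the resulting pairs. The areas $|E^n|$ are bounded below. By compactness and Lemma \ref{iso}, (\ref{balance}) holds, $E^n\to F$ in $L^1$, and $\nu(K^n)\to\Per(F)$. By lower semicontinuity of the perimeter in an open neighborhood of $\partial F$, the length of $K^n$ outside that neighborhood tends to zero. So for large $n$ there are $s\in(1-\eta,1)$ and $s'\in(1,1+\eta)$ such that $s\partial F\subset E^n$, while $s'\partial F$ avoids $E^n\cup K^n$.

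In the approximating configurations, for large $N$, a single island then contains the curve $s\partial F$ and avoids $s'\partial F$. Islands are simply connected, so it is an $\eta$-facet. This contradicts the choice of the configurations.
\end{proof}

\begin{proposition}\label{key}
For each $\eta$ there is $c(\eta)>0$ such that, for large $N$, all $D\in\mathcal D_N$ and all $w\in[\eta,2]$,
\[
Q_D(V\ge wN^2,\text{ no $\eta$-facet})\le e^{-(qw+c(\eta))N}.
\]
\end{proposition}

\begin{proof}
We may assume that $\gamma<\min(q,4\beta-q)$. Put $p=q+\gamma/2$ and, for $q'<q$,
\[
W=\max_{D\in\mathcal D_N}Q_D[e^{pV/N};\text{ no $\eta$-cover}],\qquad W'=\max_{D\in\mathcal D_N}Q_D[e^{q'V/N}].
\]
Both are finite, since $V\le NH/4$.

Write $V=V_{\rm out}+A+V'$, where $V'$ is the volume of $\ph-1$ on the union of the large islands. This union belongs to $\mathcal D_N$. If none of its components is a cover, then none of their own islands can be one. Conditioning on the islands and on the heights outside the large ones, we get
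\[
W\le\max_DQ_D[e^{pV_{\rm out}/N}]+W\max_DQ_D\big[e^{p(V_{\rm out}+A)/N};A>0,\text{ no $\eta$-facet}\big].
\]
Choose $\delta$ small, depending on $\gamma$. By H\"older's inequality and Lemmas \ref{out} and \ref{gap}, $W\le C+o(1)W$. So $W$ is bounded in $N$. The same argument, with the first statement of Lemma \ref{gap}, bounds $W'$.

The bound on $W$ gives $Q_D(V\ge wN^2,\text{ no $\eta$-cover})\le Ce^{-pwN}$, which is enough. Let $\mathcal E$ be the remaining event, that there is an $\eta$-cover but no $\eta$-facet. On $\mathcal E$ we have $A\ge|F|N^2/2$, if $\delta$ is small. By the same conditioning and H\"older's inequality,
\begin{align*}
Q_D(V\ge wN^2,\mathcal E)&\le e^{-q'wN}\,W'\,Q_D[e^{q'(V_{\rm out}+A)/N};\mathcal E]\\
&\le C(q')\,e^{-q'wN}\,Q_D[e^{pA/N};\mathcal E]^{q'/p}.
\end{align*}
By Lemma \ref{gap}, the last expectation is at most $e^{-\gamma|F|N/4}$. It remains to take $q'$ close to $q$.
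\end{proof}

\subsection{End of the proof}\label{send}

Let $v=\lambda N^3$, and construct $D_1\supset D_2\supset\cdots$ from $D_0=\Lambda_N$. Put
\[
V_l=\sum_{x\in D_l}(\ph_x-l),\qquad v_l=v-(V-V_l).
\]
The $\mathcal F_l$-measurable number $v_l$ is the volume that still has to be placed above the level $l$. Under $P_N$, given $\mathcal F_l$, the field $\ph-l$ on $D_l$ has the law $Q_{D_l}(\cdot\mid V\ge v_l)$. By the FKG inequality this law dominates $Q_{D_l}$. So (\ref{dev}) shows that, for any deterministic set $S$, typically
\begin{equation}\label{notlow}
\sum_{x\in S\cap D_l}(\ph_x-l)\ge-N^{3/2}\quad\text{for all }l\le N^3 .
\end{equation}
Typically also $\max\ph\le H\le CN^2$, by (\ref{tight}), so only these levels matter. Proposition \ref{price} shows that $V_l-v_l=V-v=o(N^2)$ in probability.

Under $Q_N$, the variable $V_l$ is symmetric given $\mathcal F_l$. Hence $Q_N(v_l\le k)\le2e^{-G(v-k)}$. For any class $\mathcal D$ of domains, any event $\mathcal E$ for the field $\ph-l$ on $D_l$ and its islands, and $-\infty\le k'<k$, it follows that
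\begin{equation}\label{compare}
P_N(D_l\in\mathcal D,\ k'<v_l\le k,\ \mathcal E)\le2e^{G(v)-G(v-k)}\max_{D\in\mathcal D}Q_D(\mathcal E,\ V>k').
\end{equation}

Let $w_0=|F|/2$ if $F\ne\emptyset$, and $w_0=\frac12$ otherwise. Define
\[
L=\min\{l:v_l\le w_0N^2\},\qquad\Phi=\text{the largest component of }D_L .
\]
Then $1\le L\le\max\ph$ for large $N$. Since $v_l-v_{l+1}\le|D_{l+1}|\le N^2$, typically $v_l\le V_l\le2N^2$ for $l\in\{L-1,L\}$.

\emph{These two levels lie over $F$.} Let $l\in\{L-1,L\}$, $0<\tau<M$ and $S=\{u>M-\tau\}_N$. Since $\ph<l$ off $D_l$, Theorem \ref{shape} and (\ref{notlow}) for $S^c$ give
\[
2N^2\ge V_l\ge|S|\big((M-\tau)N-l\big)-o(N^3).
\]
As $\tau$ is arbitrary, $l\ge(M-o(1))N$. The same two facts now give
\[
-N^{3/2}\le\sum_{x\in D_l\setminus S}(\ph_x-l)\le-\tfrac\tau2N|D_l\setminus S|+o(N^3),
\]
so $|D_l\setminus S|=o(N^2)$. Letting $\tau\to0$ slowly, we find $\eps_N\to0$ such that typically $D_{L-1},D_L\in\mathcal D_N$.

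\emph{Proof of (i).} Let $\eta\le\min(w_0,\frac15)$. Cut $(\eta,2]$ into intervals shorter than $c(\eta)/2q$, and use (\ref{compare}) with Propositions \ref{price} and \ref{key}. We find that the following is typical: for every $l\le N^3$ with $D_l\in\mathcal D_N$ and $\eta N^2<v_l\le2N^2$, some component of $D_{l+1}$ is an $\eta$-facet.

This applies to $l=L-1$. So (\ref{balance}) holds and $\Phi$ is an $\eta$-facet, which is (i). Taking $S=((1-\eta)F)_N$ and $l=L$ in (\ref{notlow}) gives $L\le(M+o(1))N$, so $L/N\to M$. Note also that (\ref{balance}) implies $4\beta|F|>\Per(F)\ge4(\beta-\ln3)|F|^{1/2}$, which is the bound on $|F|$ quoted in Section 2.

\emph{No volume is left over.} Suppose that $v_L>\eta N^2$. Then, by the same typical event, $D_{L+1}$ contains $S=((1-\eta)F)_N$. By (\ref{notlow}),
\[
V_L=|S|+\sum_{x\in S}(\ph_x-L-1)+\sum_{x\in D_L\setminus S}(\ph_x-L)\ge|S|-2N^{3/2}\ge0.6\,|F|N^2 .
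\]
This contradicts $V_L\le(|F|/2+o(1))N^2$. So for every $\eta>0$, typically
\begin{equation}\label{left}
v_L\le V_L\le\eta N^2 .
\end{equation}

\emph{Proof of (ii).} Fix $\delta>0$. Let $\mathcal E$ be the event that there is an island, or a connected set of sites with negative heights, of diameter at least $\delta N$. By Lemma \ref{small}(a) and symmetry, $Q_D(\mathcal E)\le CN^2e^{-c\delta N}$ for all domains. Use (\ref{compare}) with $k'=-\infty$ and $k=\eta N^2$, where $q\eta<c\delta/2$, and sum over $l$. By (\ref{left}), typically $\mathcal E$ does not occur for $\ph-L$ on $D_L$. In particular all components of $D_{L+1}$ have diameter less than $\delta N$. As $\{\ph>L\}\subset D_{L+1}$, (ii) follows.

\emph{Proof of (iii).} The level $L$ is a stopping time. Given $\mathcal F_L$, we can couple $\ph-L$ on $D_L$ with a field $\psi\le\ph-L$ of law $Q_{D_L}$. By (\ref{left}) and (\ref{dev}), the sum of $\ph-L-\psi$ over $D_L$ is $o(N^2)$ in probability. So the two fields agree at all but $o(N^2)$ sites.

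It remains to prove the law of large numbers for $\psi$. Take two nonadjacent disjoint squares of side $K$ in $((1-\eta)F)_N$, and reveal the clusters of $\psi$ that are not contained in them. With probability tending to $1$ as $K\to\infty$, what remains of each square contains the concentric square of side $K/2$. The fields on the two remaining sets are independent and have zero boundary values, so near the centers their laws are close to $\mu$. Chebyshev's inequality now gives (iii). \qed

\section{Proof of the No Facet theorem}

Let $\beta\le\beta_r$, so that $\nu=0$ by Proposition \ref{equiv}. For $t\ge0$, the sets $\{u\ge t\}\cap\Omega$ and $\{u>t\}$ are bell-shaped, and hence have null boundaries. If their difference had positive area, $u$ would be constant on some disc in $\Omega$. Lemma \ref{cheeger} would then give $q\le0$, which is false.

So the values of $u$ on $\Omega$ have an atomless distribution, and the area of $\{|u-t|\le\eps\}\cap\Omega$ tends to $0$ with $\eps$, uniformly in $t$. For every $l$,
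\[
N^{-2}\big(n_\ph(l)-n_\ph(l+1)\big)\le\big|\{|u-l/N|\le\eps\}\cap\Omega\big|+\eps^{-1}\|\ph^N-u\|_1 .
\]
Theorem \ref{shape} completes the proof. \qed

\section{Proof of the No Hairs theorem}

On $D_L$ the field $\ph-L$ dominates a field of law $Q_{D_L}$. So the lower bound follows from Lemma \ref{small}(d) and symmetry.

For the upper bound we sort nested contours by their size, as in Section 5 of \cite{BSS}. Fix a small $\delta$ and a large $K$. Typically all components of $D_{L+1}$ have diameter less than $\delta N$. For $n=1,2,4,\dots\le\delta N$ put $k_n=\lceil K(1+n^{-1}\ln N)\rceil$. The sum of the $k_n$ is at most $CK\ln N$.

Suppose that $\ph_x>L+CK\ln N$. The components of $x$ in $D_l$, $L<l\le\ph_x$, are nested. So for some $n$, more than $k_n$ consecutive ones have diameter in $[n,2n)$. Hence there is $l\le N^3$ such that the component $I$ of $x$ in $D_l$ has diameter less than $2n$, and the following event $\mathcal E$ occurs inside $I$: after $k_n$ more levels, the component of $x$ still has diameter at least $n$. By iterating Lemma \ref{small}(a) if $n$ is large, and by Lemma \ref{small}(d) otherwise,
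\[
Q_I(\mathcal E)\le Ce^{-cnk_n}\le Ce^{-cK(n+\ln N)} .
\]
By Lemma \ref{small}(b) and the Cauchy--Schwarz inequality, for $k\ge1$,
\[
Q_I(\mathcal E,\ V>k-1)\le Q_I(\mathcal E)^{1/2}e^{Cn-ck/n}.
\]
For $k=1$ this also holds without the condition on $V$.

Fix $x$, $l$ and $n$. We repeat the derivation of (\ref{compare}), now conditioning on everything outside $I$, and split according to the volume that has to be placed in $I$. By (\ref{crude}), the $P_N$-probability of the above situation is at most
\[
2\max_IQ_I(\mathcal E)^{1/2}\sum_{k\ge1}e^{C(\sqrt k+k/N)+Cn-ck/n}.
\]
If $\delta$ is small, then $Ck/N\le ck/3n$. Also $C\sqrt k\le ck/3n+C'n$. So the sum is at most $e^{C''n}$, and the whole expression is at most $N^{-6}$ when $K$ is large. Summing over $x$, $l$ and $n$ finishes the proof. \qed

\begin{thebibliography}{CLMST}

\bibitem[AFP]{AFP} L. Ambrosio, N. Fusco and D. Pallara: \textit{Functions of Bounded Variation and Free Discontinuity Problems}, Oxford University Press, 2000.

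\bibitem[BFM]{BFM} J. Bricmont, A. El Mellouki and J. Fr\"ohlich: \textit{Random surfaces in statistical mechanics: roughening, rounding, wetting,\dots}, J. Stat. Phys. \textbf{42}, 743--798 (1986).

\bibitem[BSS]{BSS} T. Bodineau, R.H. Schonmann and S. Shlosman: \textit{3D crystal: how flat its flat facets are?}, Comm. Math. Phys. \textbf{255}, 747--766 (2005).

\bibitem[CLMST]{CLMST} P. Caputo, E. Lubetzky, F. Martinelli, A. Sly and F.L. Toninelli: \textit{Scaling limit and cube-root fluctuations in SOS surfaces above a wall}, J. Eur. Math. Soc. \textbf{18}, 931--995 (2016).

\bibitem[CP]{CP} O. Cohen-Alloro and R. Peled: \textit{Rarity of extremal edges in random surfaces and other theoretical applications of cluster algorithms}, Ann. Appl. Probab. \textbf{30} (2020).

\bibitem[DL]{DL} Durand and Lammers: article on the BKT transition and the surface tension (2026), as described in Section 1.1 of \cite{L}.

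\bibitem[DZ]{DZ} A. Dembo and O. Zeitouni: \textit{Large Deviations Techniques and Applications}, 2nd ed., Springer, 1998.

\bibitem[F]{F} K.J. Falconer: \textit{The Geometry of Fractal Sets}, Cambridge University Press, 1985.

\bibitem[FrSp]{FrSp} J. Fr\"ohlich and T. Spencer: \textit{The Kosterlitz--Thouless transition in two-dimensional abelian spin systems and the Coulomb gas}, Comm. Math. Phys. \textbf{81}, 527--602 (1981).

\bibitem[G]{G} J. Ginibre: \textit{General formulation of Griffiths' inequalities}, Comm. Math. Phys. \textbf{16}, 310--328 (1970).

\bibitem[HKS]{HKS} D. Halikias, B. Klartag and B.A. Slomka: \textit{Discrete variants of Brunn--Minkowski type inequalities}, Ann. Fac. Sci. Toulouse Math. \textbf{30} (2021), arXiv:1911.04392.

\bibitem[IS1]{IS1} D. Ioffe and S. Shlosman: \textit{Ising model fog drip: the first two droplets}, arXiv:0710.5848.

\bibitem[IS2]{IS2} D. Ioffe and S. Shlosman: \textit{Formation of facets for an effective model of crystal growth}, arXiv:1704.06760.

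\bibitem[IV]{IV} D. Ioffe and Y. Velenik: \textit{Low-temperature interfaces: prewetting, layering, faceting and Ferrari--Spohn diffusions}, arXiv:1611.00658.

\bibitem[L]{L} P. Lammers: \textit{A dichotomy theory for the height functions of the BKT transition}, arXiv:2211.14365.

\bibitem[LO]{LO} P. Lammers and S. Ott: \textit{Delocalisation and absolute-value-FKG in the solid-on-solid model}, Probab. Theory Related Fields \textbf{188} (2024), arXiv:2101.05139.

\bibitem[M]{M} S. Miracle-Sol\'e: \textit{Surface tension, step free energy and facets in the equilibrium crystal}, J. Stat. Phys. \textbf{79}, 183--214 (1995).

\bibitem[Sh]{Sh} S. Sheffield: \textit{Random Surfaces}, Ast\'erisque \textbf{304} (2005), arXiv:math/0304049.

\bibitem[SS]{SS} R.H. Schonmann and S. Shlosman: \textit{Constrained variational problem with applications to the Ising model}, J. Stat. Phys. \textbf{83}, 867--905 (1996).

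\end{thebibliography}
\end{document}
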